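\documentclass[a4paper]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Act}{\operatorname{Act}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\FSym}{\operatorname{FSym}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\ha}{\widehat{\alpha}}
\newcommand{\hb}{\widehat{\beta}}

\begin{document}
\title{Actions of $\Z$ along orbits, ergodic cocycles, and the isomorphism problem for amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
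We prove that the isomorphism problem of ergodic theory has the same Borel complexity for all countably infinite amenable groups. More precisely, if $\Gamma$ and $G$ are countable amenable groups and $G$ is infinite, then isomorphism of arbitrary probability measure preserving actions of $\Gamma$ is Borel reducible to isomorphism of free, mixing, zero entropy actions of $G$. As an application, the latter relation is complete analytic. This extends a theorem of Foreman, Rudolph and Weiss from $\Z$ to all infinite amenable groups, by a proof that does not use their theorem. Together with the nonamenable case, due to Gardella and Lupini, it shows that there is no countably infinite group for which isomorphism of free ergodic actions is Borel.
\end{abstract}

\section{Introduction}

\subsection{The isomorphism problem for actions of a group}

In 1932 von Neumann proposed to classify measure preserving systems up to isomorphism \cite{vN}. There are complete answers for some classes, such as ergodic transformations with discrete spectrum and Bernoulli shifts. In general there are obstructions of a descriptive set theoretic nature. Hjorth \cite{Hj} proved that ergodic transformations cannot be classified by countable structures, and that isomorphism of arbitrary measure preserving transformations is not a Borel relation. His proof of the second statement uses nonergodic transformations. The ergodic case was settled ten years later.

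\begin{theorem}[Foreman, Rudolph and Weiss \cite{FRW}]\label{thm:FRW}
The set of pairs of isomorphic ergodic transformations is complete analytic. In particular, it is not Borel.
\end{theorem}

Later work has shown that isomorphism of countable graphs reduces to this relation (see \cite{Fo}), and that the conclusion persists in smaller classes of transformations. Kunde treated weakly mixing diffeomorphisms \cite{Ku}, and Gerber and Kunde have announced versions with stronger mixing properties.

The same problem makes sense for every countably infinite group $G$: is isomorphism of free ergodic actions of $G$ a Borel relation? See the book of Kechris \cite{KeG} and the introduction of \cite{GL}. Epstein and T\"ornquist gave a negative answer for groups with a nonabelian free normal subgroup \cite{ET}, and Gardella and Lupini did so for all nonamenable groups.

\begin{theorem}[Gardella and Lupini \cite{GL}]\label{thm:GL}
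If $G$ is a countable nonamenable group, then isomorphism of free ergodic actions of $G$ is not Borel.
\end{theorem}

These proofs rest on rigidity phenomena that amenable groups do not have. For infinite amenable groups, Foreman and Weiss showed that free ergodic actions cannot be classified by countable structures \cite{FW}. This does not decide whether the relation is Borel, and to our knowledge that question has remained open for general amenable groups. We answer it here.

\begin{theorem}\label{thm:complete}
Let $G$ be a countably infinite amenable group. Isomorphism of free, mixing, zero entropy actions of $G$ is complete analytic, and isomorphism of countable graphs is Borel reducible to it.
\end{theorem}

\begin{corollary}\label{cor:all}
For every countably infinite group $G$, isomorphism of free ergodic actions of $G$ is not Borel.
\end{corollary}

\subsection{Dependence on the acting group}

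Two complete analytic equivalence relations can be very different from the point of view of Borel reducibility. Thus one can ask whether actions of $\Z^2$ are harder to classify than actions of $\Z$, or whether actions of a locally finite group are easier. Our main result, from which we derive Theorem \ref{thm:complete}, says that among infinite amenable groups the acting group makes no difference.

\begin{theorem}\label{thm:main}
Let $\Gamma$ and $G$ be countable amenable groups, with $G$ infinite. There is a Borel map that sends each probability measure preserving action of $\Gamma$ on $[0,1]$ to a free, mixing, zero entropy action of $G$, in such a way that two actions of $\Gamma$ are isomorphic if and only if their images are isomorphic.
\end{theorem}

The actions of $\Gamma$ are not assumed to be free or ergodic. Hence these assumptions make no difference either.

\begin{corollary}\label{cor:bireducible}
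Let $G$ be a countably infinite amenable group. Consider the isomorphism relation on any of the following classes of actions of $G$: all actions, free ergodic actions, or free mixing actions with zero entropy. Each of these relations is Borel bireducible with isomorphism of ergodic transformations.
\end{corollary}

Already for $G=\Z$ this says more than Theorem \ref{thm:FRW}. A classification of mixing transformations with zero entropy would classify all actions of all countable amenable groups.

\subsection{Writing sequences along orbits}

Our method comes from a transfer argument in symbolic dynamics. Carrasco-Vargas \cite{CV} extended Miller's theorem on Medvedev degrees of effective subshifts from $\Z$ to all infinite finitely generated groups with decidable word problem. Such a group may have no subgroup isomorphic to $\Z$, but by a theorem of Seward \cite{Se} it carries a translation-like action of $\Z$. Following Jeandel \cite{Je}, one can record this action in a first layer and write one-dimensional sequences along its orbits in a second layer. The point of \cite{CV} is that the auxiliary action of $\Z$ can be chosen so that the transfer preserves complexity exactly. In the main case, it is built by joining finite pieces.

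We follow the same plan in the measurable category. The first layer is a free ergodic action $G\curvearrowright Y$. By the theorem of Ornstein and Weiss, its orbits are the orbits of an action of $\Z$, and we can write independent sequences along them. If $Y$ has zero entropy, then every isomorphism between the resulting systems respects the first layer. However, the second layer is only a Bernoulli shift, and remembers almost nothing. We therefore cut the orbits into finite pieces and join them again using elements of a larger amenable group $\Lambda$, which contains $\Gamma$, the shift, and the finitary permutations of $\Z$. After infinitely many such steps we obtain a cocycle $c\colon G\times Y\to\Lambda$.

Each action $\alpha$ of $\Gamma$ defines an action $\ha$ of $\Lambda$ on a space of sequences, and thus a skew product $X_\alpha$ over $Y$. The definitions are in Section \ref{sec:cocycle}. The following result is the core of the paper.

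\begin{theorem}\label{thm:transfer}
Let $\Gamma$ and $G$ be as in Theorem \ref{thm:main}, and let $G\curvearrowright Y$ be free and ergodic, with zero entropy. There is a cocycle $c\colon G\times Y\to\Lambda$ such that the following hold for all actions $\alpha,\beta$ of $\Gamma$.
\begin{enumerate}
\item $X_\alpha$ is free and has zero entropy. It is mixing if $Y$ is mixing.
\item Every isomorphism $\Phi\colon X_\alpha\to X_\beta$ has the form $\Phi(y,w)=(Sy,\phi_y w)$, where $S$ is an automorphism of the action $G\curvearrowright Y$.
\item If such a $\Phi$ exists, then $\ha$ is isomorphic to $\hb\circ\theta$ for some automorphism $\theta$ of $\Lambda$. If $S$ is the identity, then $\theta$ can be taken to be the identity.
\end{enumerate}
\end{theorem}

Several other ideas in the proof are borrowed. The use of orbit equivalence to carry relative statements from $\Z$ to amenable groups is due to Rudolph and Weiss \cite{RW}. The existence of ergodic cocycles with values in an amenable group is classical, see \cite{GS}. The compactness argument in Lemma \ref{lem:open} is a relative version of del Junco's proof that disjointness is a $G_\delta$ condition \cite{dJ81}, which was combined with entropy in \cite{FW}. Preserving mixing in a limit by controlling correlations uniformly over the group is the idea behind Tikhonov's metric \cite{Ti}.

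\subsection*{Paper structure}

Section \ref{sec:prelim} collects notation and the known results that we use. In Section \ref{sec:cocycle} we construct the cocycle, and in Section \ref{sec:skew} we prove Theorem \ref{thm:transfer}. Theorems \ref{thm:main} and \ref{thm:complete} and their corollaries are deduced in Section \ref{sec:complexity}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Actions and Borel reductions}

By an \emph{action} we mean a measure preserving left action of a countable group on a standard probability space. We neglect null sets. For a standard probability space $(W,m)$, the group $\Aut(W,m)$ is Polish in the weak topology. We write $K=[0,1]$, and we denote by $\Act(G)$ the Polish space of homomorphisms $G\to\Aut(K,\Leb)$. Actions on another fixed nonatomic standard probability space are regarded as elements of $\Act(G)$ through a fixed isomorphism. A \emph{joining} of two actions is an invariant probability measure on their product which has the given marginals.

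An equivalence relation $E$ is \emph{Borel reducible} to an equivalence relation $E'$ if there is a Borel map $f$ such that $x\mathrel{E}x'$ if and only if $f(x)\mathrel{E'}f(x')$. They are \emph{Borel bireducible} if each is reducible to the other. An analytic set is \emph{complete analytic} if every analytic subset of a Polish space is its preimage under some Borel map. We apply this term to an equivalence relation by viewing it as a set of pairs. Isomorphism is an analytic relation on $\Act(G)$, and the classes of actions in Corollary \ref{cor:bireducible} are Borel. We refer to \cite{KeC,KeG} for this material.

Our source of complexity is the following result about groups with underlying set $\N$.

\begin{theorem}[\cite{DM}, \cite{PS}]\label{thm:tfab}
Isomorphism of countably infinite torsion-free abelian groups is complete analytic, and isomorphism of countable graphs is Borel reducible to it.
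\end{theorem}

\subsection{Amenable groups}

Let $G$ be a countably infinite amenable group. We use the following four results.

\begin{theorem}[Dye \cite{Dy}, Ornstein and Weiss \cite{OW}]\label{thm:OW}
The orbit equivalence relation $R$ of a free ergodic action of $G$ is isomorphic to that of the dyadic odometer. Thus $R$ is the orbit relation of a free action of $\Z$, and it is an increasing union of Borel equivalence relations $R_r$ whose classes have exactly $2^r$ elements.
\end{theorem}

\begin{theorem}[see \cite{GTW}]\label{thm:disjoint}
The only joining of a Bernoulli shift of $G$ with a zero entropy action of $G$ is the product measure.
\end{theorem}

Here the base of the Bernoulli shift is any standard probability space. The second action need not be ergodic, as one sees by decomposing the joining into ergodic components.

\begin{theorem}[Danilenko \cite{Da}]\label{thm:Da}
The group $G$ has a free mixing action with zero entropy.
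\end{theorem}

\begin{theorem}[del Junco \cite{dJ78}]\label{thm:chacon}
Chacon's transformation, which is ergodic and aperiodic and has zero entropy, commutes only with its own powers.
\end{theorem}

\subsection{Cocycles and skew products}

Let $G\curvearrowright(Y,\mu)$ be a free action with orbit relation $R$, and let $\Lambda$ be a countable group. A \emph{cocycle} is a measurable map $c\colon G\times Y\to\Lambda$ such that $c(gh,y)=c(g,hy)c(h,y)$. By freeness we can also regard $c$ as a function on $R$, and we write $c(y',y)=c(g,y)$ when $y'=gy$. We fix an enumeration $(g_l)_{l\ge1}$ of $G$. The set of cocycles is complete for the metric
\[
d(c,c')=\sum_{l\geq 1}2^{-l}\mu\{y\mid c(g_l,y)\ne c'(g_l,y)\}.
\]

\begin{definition}
A cocycle $c$ is \emph{ergodic} if for all non-null sets $E,F\subset Y$ and every $\lambda\in\Lambda$, there is $g\in G$ such that $\{y\in E\mid gy\in F,\ c(g,y)=\lambda\}$ is non-null.
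\end{definition}

An ergodic cocycle takes every value in $\Lambda$ with positive probability. The case $\lambda=1$ of the definition has two further consequences.
\begin{enumerate}
\item[(E1)] If $f$ is a measurable map from $Y$ to a standard Borel space, and $f(gy)=f(y)$ whenever $c(g,y)=1$, then $f$ is constant.
\item[(E2)] If $G$ is infinite, then for almost every $y$ there are infinitely many $g$ with $c(g,y)=1$.
\end{enumerate}
For (E2), note that $\mu$ is nonatomic, and partition $Y$ into any finite number of non-null sets. Almost every $y$ is sent into each of them by some $g$ with $c(g,y)=1$.

Given an action $\rho$ of $\Lambda$ on $(W,m)$, the \emph{skew product} is the action of $G$ on $(Y\times W,\mu\times m)$ defined by $g(y,w)=(gy,\rho(c(g,y))w)$. If $G$ is amenable with left F\o lner sequence $(F_n)$, the Abramov--Rokhlin formula \cite{WZ} says that the entropy of the skew product is
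\begin{equation}\label{eq:AR}
h(Y)+\sup_P\lim_{n\to\infty}\frac1{|F_n|}\int H_m\Big(\bigvee_{g\in F_n}\rho(c(g,y))^{-1}P\Big)\,d\mu(y),
\end{equation}
where $P$ ranges over the finite partitions of $W$.

\section{Cocycles built from actions of $\Z$}\label{sec:cocycle}

In this section we construct the cocycle of Theorem \ref{thm:transfer}. Here and in Section \ref{sec:skew} we fix $\Gamma$, $G$ and $(Y,\mu)$ as in that theorem. Passing to a topological model, we assume that $Y$ is compact, metrizable and zero-dimensional, and that $G$ acts continuously. By Theorem \ref{thm:OW}, the orbit relation $R=\bigcup_rR_r$ is generated by an aperiodic transformation $\tau$. We define the cocycle $k_0\colon R\to\Z$ by $y'=\tau^{k_0(y',y)}y$.

\subsection{The group $\Lambda$ and its actions}

Let $\FSym(\Z)$ be the group of finitely supported permutations of $\Z$, and let $s$ be the permutation $i\mapsto i+1$. We define
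\[
H=\FSym(\Z)\rtimes\langle s\rangle,\qquad \Lambda=\Gamma\times H.
\]
Both groups are countable and amenable. We regard $\Gamma$ and $H$ as subgroups of $\Lambda$. The group $\Lambda$ acts on $\Z$ through $H$, and we write this action as $\lambda\cdot i$.

Let $W=K^{\Z}\times K^{\Lambda}$, with the product $m$ of Lebesgue measures. For $\alpha\in\Act(\Gamma)$ we define an action $\ha$ of $\Lambda$ on $(W,m)$ as follows. If $\lambda=(\gamma,h)$, then
\[
(\ha(\lambda)w)_i=\alpha(\gamma)\,w_{h^{-1}(i)}\quad(i\in\Z),\qquad
(\ha(\lambda)w)_{\lambda'}=w_{\lambda^{-1}\lambda'}\quad(\lambda'\in\Lambda).
\]
Once a cocycle $c\colon G\times Y\to\Lambda$ is given, $X_\alpha$ denotes the skew product of $Y$ and $\ha$.

We need a single cocycle that works for all $\alpha$, so we put the actions $\ha$ in a compact family. Let $\Omega=(K^\Gamma)^{\Z}\times K^\Lambda$. The group $\Lambda$ acts continuously on $\Omega$ by the formulas above, with $\alpha$ replaced by the left shift of $\Gamma$ on $K^\Gamma$. For each shift invariant probability measure $\nu$ on $K^\Gamma$, the measure $m_\nu=\nu^{\Z}\times\Leb^\Lambda$ is $\Lambda$-invariant. Each $\ha$ is isomorphic to some $(\Omega,m_\nu)$: take for $\nu$ the image of $\Leb$ under $x\mapsto(\alpha(\gamma^{-1})x)_{\gamma\in\Gamma}$.

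Let $\mathcal J$ be the set of probability measures on $Y\times\Omega\times Y$, with coordinates $(y,\omega,y')$, under which $y'$ has law $\mu$ and $(y,\omega)$ has law $\mu\times m_\nu$ for some invariant $\nu$. As $\nu\mapsto m_\nu$ is continuous, $\mathcal J$ is weak* compact. Given a cocycle $c$, let $\mathcal J(c)$ be the set of those $\eta\in\mathcal J$ that are invariant under all the maps
\[
(y,\omega,y')\mapsto(gy,\ c(g,y)\omega,\ gy'),\qquad g\in G.
\]
For $i,j\in\Z$ and $g\in G$, we also define
\[
p_{ij}(c,g)=\mu\{y\mid c(g,y)\cdot i=j\}.
\]

\begin{definition}
A cocycle $c$ is \emph{separating} if $\omega$ is independent of $(y,y')$ under every $\eta\in\mathcal J(c)$. It is \emph{escaping} if for all $i,j\in\Z$ we have $p_{ij}(c,g)\to0$ as $g\to\infty$.
\end{definition}

The remainder of this section is devoted to the following result.

\begin{proposition}\label{prop:cocycle}
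There is a cocycle $c\colon G\times Y\to\Lambda$ that is ergodic, separating, and escaping.
\end{proposition}

\subsection{Straight cocycles}

The cocycle $s^{k_0}$ describes the operation of writing a sequence along each orbit of $\tau$. We will use a slightly larger class.

\begin{definition}
A cocycle $c$ is \emph{straight} if it can be written as
\[
c(y',y)=b(y')\,s^{k(y',y)}\,b(y)^{-1},
\]
where $b\colon Y\to\Lambda$ is measurable, $k\colon R\to\Z$ is a cocycle, and the equivalence relation $\{k=0\}$ has finite classes.
\end{definition}

For such a $k$, each set $\{g\in G\mid k(g,y)=n\}$ is finite. Indeed, the corresponding points $gy$ lie in one class of $\{k=0\}$.

\begin{lemma}\label{lem:straight}
Straight cocycles are escaping and separating.
\end{lemma}

\begin{proof}
Let $c,b,k$ be as in the definition. Fix $i,j\in\Z$ and $\varepsilon>0$, and take a finite set $Q\subset\Lambda$ with $\mu(b^{-1}(Q))>1-\varepsilon$. If $b(y),b(gy)\in Q$ and $c(g,y)\cdot i=j$, then $k(g,y)$ belongs to the finite set $Q^{-1}\cdot j-Q^{-1}\cdot i$. For each $y$ this happens for finitely many $g$. By dominated convergence, $\limsup_{g}p_{ij}(c,g)\le2\varepsilon$. Thus $c$ is escaping.

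We now show that $c$ is separating, that is, that under every $\eta\in\mathcal J(c)$ the conditional law of $\omega$ given $(y,y')$ is the corresponding measure $m_\nu$. The change of variables $\omega\mapsto b(y)^{-1}\omega$ does not affect this statement, so we may assume that $c=s^k$. The element $s$ acts on $\Omega$ by permuting the coordinates, and all its orbits on $\Z\sqcup\Lambda$ are infinite. Hence we can identify $(\Omega,m_\nu)$ with a product $(L^{\Z},\kappa^{\Z})$ in such a way that $(s^n\omega)_{i+n}=\omega_i$.

Let $G$ act on $Y\times\Z$ by $g(y,i)=(gy,i+k(g,y))$. This action is free, and each orbit meets each level $Y\times\{j\}$ in a finite set. Therefore it has a Borel transversal $D$: in each orbit, take the first level that it meets in a fixed enumeration of $\Z$, and the least point on this level in a fixed Borel linear order of $Y$. For $(y,i)\in Y\times\Z$, let $g_{y,i}$ be the unique element of $G$ that sends $(y,i)$ into $D$, and let $j_{y,i}=i+k(g_{y,i},y)$.

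Consider the Bernoulli shift $(L^{G\times\Z},\kappa^{G\times\Z})$, with action $(h\xi)(g,j)=\xi(gh,j)$. Define $\pi(y,\xi)\in L^{\Z}$ by
\[
\pi(y,\xi)_i=\xi(g_{y,i},j_{y,i}).
\]
For fixed $y$ the pairs $(g_{y,i},j_{y,i})$, $i\in\Z$, are distinct. Thus $\pi(y,\cdot)$ sends $\kappa^{G\times\Z}$ to $\kappa^{\Z}$. Replacing $(y,i)$ by $h(y,i)$ replaces $(g_{y,i},j_{y,i})$ by $(g_{y,i}h^{-1},j_{y,i})$, and so $\pi(hy,h\xi)=s^{k(h,y)}\pi(y,\xi)$. This shows that $(y,\xi)\mapsto(y,\pi(y,\xi))$ is a factor map from the product of $Y$ and the Bernoulli shift onto the skew product $Y\times\Omega$.

Disintegrating along this factor map, we lift $\eta$ to an invariant law of triples $(y,\xi,y')$, under which $\xi$ has law $\kappa^{G\times\Z}$ and $(y,\pi(y,\xi),y')$ has law $\eta$. The law of $(y,y')$ is a self-joining of $Y$, so it has zero entropy. By Theorem \ref{thm:disjoint}, $\xi$ is independent of $(y,y')$. Hence the conditional law of $\omega=\pi(y,\xi)$ given $(y,y')$ is $\kappa^{\Z}$.
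\end{proof}

\subsection{Two families of open conditions}

Straight cocycles are not ergodic, and we will have to pass to a limit. The next lemma allows us to keep the separating property when doing so.

\begin{lemma}\label{lem:open}
The set of separating cocycles is a countable intersection $\bigcap_{n\ge1}U_n$ of open sets.
\end{lemma}

\begin{proof}
Let $(f_l,f'_l)_{l\ge1}$ be a dense sequence in the product of the unit balls of $C(\Omega)$ and $C(Y\times Y)$. The function
\[
\Delta(\eta)=\sum_{l\ge1}2^{-l}\Big|\int f_l(\omega)f'_l(y,y')\,d\eta-\int f_l(\omega)\,d\eta\int f'_l(y,y')\,d\eta\Big|
\]
is continuous on $\mathcal J$, and vanishes exactly when $\omega$ is independent of $(y,y')$. Let $U_n$ be the set of cocycles $c$ such that $\Delta<1/n$ on $\mathcal J(c)$. We only need to check that the complement of $U_n$ is closed.

Suppose that $c_t\to c$, and that $\eta_t\in\mathcal J(c_t)$ satisfies $\Delta(\eta_t)\ge1/n$. By compactness we may assume that $\eta_t\to\eta\in\mathcal J$, and then $\Delta(\eta)\ge1/n$. We claim that $\eta\in\mathcal J(c)$.

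Fix $g\in G$, $\varepsilon>0$, and a continuous function $f$ on $Y\times\Omega\times Y$ with $|f|\le1$. Choose a locally constant map $e\colon Y\to\Lambda$ that agrees with $c(g,\cdot)$ outside a set of measure less than $\varepsilon$. For large $t$, the same holds with $c_t$ in place of $c$. The function $f_e(y,\omega,y')=f(gy,e(y)\omega,gy')$ is continuous. As $\eta_t$ is invariant and its first marginal is $\mu$, for large $t$ we have $|\int(f_e-f)\,d\eta_t|\le2\varepsilon$. The same bound follows for $\eta$. Since the first marginal of $\eta$ is also $\mu$, we obtain
\[
\Big|\int f(gy,c(g,y)\omega,gy')\,d\eta-\int f\,d\eta\Big|\le4\varepsilon.
\]
This proves the claim, and thus $c\notin U_n$.
\end{proof}

We now express ergodicity by open conditions. Let $A,B\subset Y$ be non-null clopen sets, and let $\lambda\in\Lambda$. We denote by $V(A,B,\lambda)$ the set of cocycles $c$ for which there are a Borel set $A'\subset A$ and a Borel injection $\psi\colon A'\to B$, with graph contained in $R$, such that
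\[
\mu(A')>\tfrac12\min\{\mu(A),\mu(B)\}\qquad\text{and}\qquad c(\psi y,y)=\lambda\ \text{ for all }y\in A'.
\]
Such a map $\psi$ preserves $\mu$. Note that there are countably many triples $(A,B,\lambda)$.

\begin{lemma}\label{lem:V}
The sets $V(A,B,\lambda)$ are open, and a cocycle that belongs to all of them is ergodic.
\end{lemma}

\begin{proof}
After shrinking $A'$ slightly, we may assume that $\psi$ is given piecewise by finitely many elements of $G$. If $c'$ is close to $c$, then $c'(\psi y,y)=\lambda$ outside a set of small measure. This proves the first assertion.

For the second, let $E,F$ be non-null sets and let $\lambda\in\Lambda$. Shrinking one of the sets, we assume that both have the same measure $t$. Take clopen sets $A,B$ with $\mu(A\triangle E)<t/10$ and $\mu(B\triangle F)<t/10$, and let $A'$ and $\psi$ be as above. Then $\mu(A')>9t/20$, so the set of $y\in A'\cap E$ with $\psi y\in F$ has measure at least $t/4$. On a non-null part of this set, $\psi$ is given by a single element of $G$.
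\end{proof}

\subsection{Rejoining finite pieces of orbits}

The following lemma is the inductive step of our construction. It is essential that its last inequality is uniform in $g$.

\begin{lemma}\label{lem:step}
Let $c$ be a cocycle, let $(A,B,\lambda)$ be as above, and let $n\in\N$ and $\varepsilon>0$. There is a straight cocycle $c'\in V(A,B,\lambda)$ such that $d(c,c')<\varepsilon$ and
\[
p_{ij}(c',g)\le p_{ij}(c,g)+\varepsilon\qquad\text{for all }g\in G\text{ and }|i|,|j|\le n.
\]
\end{lemma}

\begin{proof}
Fix $\delta>0$ with $4\delta<\varepsilon$ and $10\delta<\min\{\mu(A),\mu(B)\}$.

\smallskip
\emph{Step 1: the pieces.} Choose $r$ such that $\sum_l2^{-l}\mu\{y\mid(g_ly,y)\notin R_r\}<\delta$. We call the classes of $R_r$ \emph{pieces}. They have $q=2^r$ elements. Let $z(y)$ be the least point of the piece of $y$. By changing the function $y\mapsto c(y,z(y))$ on a set $Y_0$ of measure less than $\delta$, we obtain a function $a\colon Y\to\Lambda$ with finite range $Q$. Thus
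\begin{equation}\label{eq:a}
c(y',y)=a(y')a(y)^{-1}\qquad\text{if }(y',y)\in R_r\text{ and }y,y'\notin Y_0.
\end{equation}

\emph{Step 2: the labels.} Let $\sigma$ be the law of $fs^u$, where $f$ is uniform on a left F\o lner set of $\Lambda$, and $u$ is independent of $f$ and uniform on $\{1,\dots,\lceil1/\delta\rceil\}$. If the F\o lner set is sufficiently invariant, then
\begin{equation}\label{eq:folner}
\|\lambda'\sigma-\sigma\|_1\le\delta\qquad\text{for all }\lambda'\in Q\cup\lambda Q.
\end{equation}
If $\ell=fs^u$ and $\ell'=f's^{u'}$ are independent samples, then $\ell'\ell^{-1}=f's^{u'-u}f^{-1}$. Conditioning on $f$, $f'$ and $u$, we see that
\begin{equation}\label{eq:spread}
\mathbb P(\ell'\ell^{-1}\cdot i=j)\le\delta\qquad\text{for all }i,j\in\Z.
\end{equation}

Let $r'>r$ be large, let $M=2^{r'}$, and consider a class $C$ of $R_{r'}$. Give the $M/q$ pieces in $C$ independent labels with law $\sigma$. For $y\in C$, put $b(y)=a(y)\ell$, where $\ell$ is the label of the piece of $y$. For $\lambda'\in\Lambda$, $g\in G$ and $|i|,|j|\le n$, define
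\begin{align*}
v_A(\lambda')&=\#\{y\in A\cap C\mid\lambda b(y)=\lambda'\},\\
v_B(\lambda')&=\#\{y\in B\cap C\mid b(y)=\lambda'\},\\
N_{g,i,j}&=\#\{y\in C\mid gy\in C,\ (gy,y)\notin R_r,\ b(gy)b(y)^{-1}\cdot i=j\}.
\end{align*}
By \eqref{eq:folner}, the expectations of $v_A$ and $v_B$ are within $\delta M$ of $|A\cap C|\sigma$ and $|B\cap C|\sigma$ in $\ell^1(\Lambda)$, respectively. By \eqref{eq:spread}, applied to $a(y)^{-1}\cdot i$ and $a(gy)^{-1}\cdot j$, the expectation of $N_{g,i,j}$ is at most $\delta M$.

Changing one label changes each of these counts by at most $2q$. By the bounded differences inequality \cite{McD}, each count differs from its expectation by more than $tM$ with probability at most $2\exp(-t^2M/(2q))$. The functions $v_A$ and $v_B$ are supported on a finite set that depends neither on $M$ nor on $C$. By freeness, there are at most $M^2$ elements $g$ for which $N_{g,i,j}$ can be nonzero. A union bound shows that if $r'$ is large, then every class $C$ has a labelling such that
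\begin{equation}\label{eq:labels}
\begin{gathered}
\big\|v_A-|A\cap C|\sigma\big\|_1\le2\delta M,\qquad
\big\|v_B-|B\cap C|\sigma\big\|_1\le2\delta M,\\
N_{g,i,j}\le2\delta M\quad\text{for all }g\in G\text{ and }|i|,|j|\le n.
\end{gathered}
\end{equation}
Write $C(y)$ for the $R_{r'}$-class of $y$. By ergodicity and the reverse martingale theorem, we can also take $r'$ so large that
\begin{equation}\label{eq:mart}
\int\frac{\min\{|A\cap C(y)|,|B\cap C(y)|\}}{M}\,d\mu(y)\ge\min\{\mu(A),\mu(B)\}-\delta.
\end{equation}
Each class has finitely many labellings, so we can choose one satisfying \eqref{eq:labels} in a Borel way. This defines a Borel function $b\colon Y\to\Lambda$ with finite range.

\smallskip
\emph{Step 3: the new cocycle.} We join the classes of $R_{r'}$ along $\tau$, leaving large gaps. Let $z'(y)$ be the least point of $C(y)$. Take an integer $J$ larger than all the numbers $|b(y')^{-1}\cdot j-b(y)^{-1}\cdot i|$, where $y,y'\in Y$ and $|i|,|j|\le n$. Define
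\[
k(y',y)=J\,k_0(z'(y'),z'(y)),\qquad c'(y',y)=b(y')\,s^{k(y',y)}\,b(y)^{-1}.
\]
The relation $\{k=0\}$ is $R_{r'}$, so $c'$ is straight.

Two points in the same piece have the same label. By \eqref{eq:a}, we have $c'(g,y)=c(g,y)$ whenever $(gy,y)\in R_r$ and $y,gy\notin Y_0$. It follows that $d(c,c')\le3\delta<\varepsilon$.

Next, fix $g\in G$ and $|i|,|j|\le n$, and consider the points $y$ with $c'(g,y)\cdot i=j$. Those with $(gy,y)\in R_r$ have measure at most $p_{ij}(c,g)+2\delta$, by the previous paragraph. Those with $(gy,y)\in R_{r'}\setminus R_r$ have measure at most $2\delta$, by \eqref{eq:labels}. There are none with $(gy,y)\notin R_{r'}$, because then $|k(g,y)|\ge J$. Thus $p_{ij}(c',g)\le p_{ij}(c,g)+4\delta$.

Finally we check that $c'\in V(A,B,\lambda)$. In each class $C$ and for each $\lambda'$, match as many points $y\in A\cap C$ with $\lambda b(y)=\lambda'$ as possible to distinct points $\psi y\in B\cap C$ with $b(\psi y)=\lambda'$. This can be done in a Borel way, and $c'(\psi y,y)=b(\psi y)b(y)^{-1}=\lambda$. By \eqref{eq:labels}, the number of points of $C$ in the domain of $\psi$ is
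\[
\sum_{\lambda'}\min\{v_A(\lambda'),v_B(\lambda')\}\ge\min\{|A\cap C|,|B\cap C|\}-4\delta M.
\]
By \eqref{eq:mart}, the domain of $\psi$ has measure at least $\min\{\mu(A),\mu(B)\}-5\delta$. This is larger than $\frac12\min\{\mu(A),\mu(B)\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cocycle}]
Let $(V_n)_{n\ge1}$ be an enumeration of the sets $V(A,B,\lambda)$. We define straight cocycles $c_n$, and open balls $O_n$ centred at them. We start with $c_0=s^{k_0}$ and any ball $O_0$. Given $c_{n-1}$ and $O_{n-1}$, Lemma \ref{lem:step} provides a straight cocycle $c_n\in O_{n-1}\cap V_n$ such that
\[
p_{ij}(c_n,g)\le p_{ij}(c_{n-1},g)+2^{-n}\qquad\text{for all }g\in G\text{ and }|i|,|j|\le n.
\]
By Lemma \ref{lem:straight}, $c_n$ belongs to $U_n$. We choose $O_n$ with radius at most $2^{-n}$, and with closure contained in the open set $O_{n-1}\cap U_n\cap V_n$.

The sequence $(c_n)$ converges to a cocycle $c$ that lies in every $U_n$ and every $V_n$. By Lemmas \ref{lem:open} and \ref{lem:V}, $c$ is separating and ergodic. For $n\ge|i|,|j|$ and all $g\in G$, we have $p_{ij}(c,g)\le p_{ij}(c_n,g)+2^{-n}$. As $c_n$ is escaping, it follows that $\limsup_gp_{ij}(c,g)\le2^{-n}$. Since $n$ can be taken arbitrarily large, $c$ is escaping.
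\end{proof}

\section{Skew products and their isomorphisms}\label{sec:skew}

In this section we prove Theorem \ref{thm:transfer} for a cocycle $c$ as in Proposition \ref{prop:cocycle}. The three items of the theorem are Propositions \ref{prop:mixing}, \ref{prop:base} and \ref{prop:fibre}.

\subsection{Mixing and entropy}

\begin{proposition}\label{prop:mixing}
For every $\alpha\in\Act(\Gamma)$, the action $X_\alpha$ is free and has zero entropy. It is mixing if $Y$ is mixing.
\end{proposition}

\begin{proof}
The action is free because its factor $Y$ is free.

Let $n_F(y)$ be the number of different values of $c(g,y)$ for $g\in F$. The integrand in \eqref{eq:AR} is at most $n_{F_n}(y)\log|P|$. Thus, to prove that the entropy is zero, it suffices to show that $\int n_{F_n}\,d\mu=o(|F_n|)$. Fix $t\ge1$. By (E2) there are a finite set $D\subset G$ and a set $Y_1\subset Y$ with $\mu(Y_1)>1-1/t$, such that for $y\in Y_1$ at least $t$ elements $h\in D$ satisfy $c(h,y)=1$. If $g\in F_n$ and $gy\in Y_1$, then by the cocycle identity $c(\cdot,y)$ takes the value $c(g,y)$ at least $t$ times on $DF_n$. Therefore
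\[
n_{F_n}(y)\le\frac{|DF_n|}{t}+\#\{g\in F_n\mid gy\notin Y_1\}.
\]
Integrating, we obtain $\limsup_n|F_n|^{-1}\int n_{F_n}\,d\mu\le2/t$, as desired.

Now suppose that $Y$ is mixing. Let $f,f'$ be bounded functions on $Y$, and let $u,u'$ be bounded functions on $W$ that depend on a finite set of coordinates $I\subset\Z\sqcup\Lambda$. The correlation of $f\otimes u$ and $f'\otimes u'$ at $g$ is
\[
\int f(gy)f'(y)\Big(\int u\big(\ha(c(g,y))w\big)\,u'(w)\,dm(w)\Big)d\mu(y).
\]
If $c(g,y)I\cap I=\emptyset$, then the inner integral equals $\int u\,dm\int u'\,dm$. Otherwise, either $c(g,y)\cdot i=j$ for some $i,j\in I\cap\Z$, or $c(g,y)$ lies in a fixed finite subset of $\Lambda$. In the second case $c(g,y)\cdot0$ lies in a fixed finite subset of $\Z$. As $c$ is escaping, the probabilities of both cases tend to $0$ when $g\to\infty$. Hence the correlation tends to $\int f\int f'\int u\int u'$. Functions of this form span a dense subspace of $L^2$, so $X_\alpha$ is mixing.
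\end{proof}

\subsection{Recovering the base and the fibre}

\begin{proposition}\label{prop:base}
Let $\Phi\colon X_\alpha\to X_\beta$ be an isomorphism. There are an automorphism $S$ of the action $G\curvearrowright Y$ and a measurable map $y\mapsto\phi_y\in\Aut(W,m)$ such that $\Phi(y,w)=(Sy,\phi_yw)$. For all $g\in G$ and almost all $y$,
\begin{equation}\label{eq:coh}
\phi_{gy}\,\ha(c(g,y))=\hb(c(g,Sy))\,\phi_y.
\end{equation}
\end{proposition}

\begin{proof}
Let $(y,w)$ have law $\mu\times m$, and let $y'$ be the first coordinate of $\Phi(y,w)$. If we identify $\ha$ with some $(\Omega,m_\nu)$, the law of $(y,w,y')$ becomes an element of $\mathcal J(c)$. Since $c$ is separating, $w$ is independent of $(y,y')$. Conditionally on $y$, the variable $y'$ is then both a function of $w$ and independent of $w$, so it is constant. That is, $y'=Sy$ for a measurable map $S$. This map preserves $\mu$ and commutes with $G$.

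The same argument applied to $\Phi^{-1}$ gives an inverse of $S$. By uniqueness of disintegration, $\Phi$ restricts for almost every $y$ to an isomorphism $\phi_y$ from the fibre over $y$ to the fibre over $Sy$. Equation \eqref{eq:coh} expresses the equivariance of $\Phi$.
\end{proof}

We have no information about the automorphism $S$, so we cannot compare the two cocycles in \eqref{eq:coh}. It is enough that each of them is ergodic. The coordinates of $W$ indexed by $\Lambda$ were included for this step.

\begin{proposition}\label{prop:fibre}
In the situation of Proposition \ref{prop:base}, there are $\phi\in\Aut(W,m)$ and an automorphism $\theta$ of $\Lambda$ such that
\[
\phi\,\ha(\lambda)\,\phi^{-1}=\hb(\theta(\lambda))\qquad\text{for all }\lambda\in\Lambda.
\]
If $S$ is the identity, then $\theta$ can be taken to be the identity.
\end{proposition}

\begin{proof}
Let $E$ be the set of $w\in W$ whose coordinate at the identity of $\Lambda$ is smaller than $1/2$. For $\lambda\ne1$ we have $m(\ha(\lambda)E\triangle E)=1/2$. Thus $\ha$ is injective, and its image $\mathcal A$ is a discrete subgroup of $\Aut(W,m)$. In particular $\mathcal A$ is closed. The same holds for $\hb$ and its image $\mathcal B$. The left and right coset spaces of a closed subgroup of a Polish group are standard Borel spaces \cite[Theorem 12.17]{KeC}.

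If $c(g,y)=1$, then \eqref{eq:coh} gives $\mathcal B\phi_{gy}=\mathcal B\phi_y$. By (E1), the coset $\mathcal B\phi_y$ is almost surely constant. The cocycle $(g,y)\mapsto c(g,Sy)$ is also ergodic, because $S$ is an automorphism of the action. The same reasoning shows that the coset $\phi_y\mathcal A$ is almost surely constant. Taking $\phi=\phi_{y_0}$ for a typical point $y_0$, we have
\[
\phi_y\in\mathcal B\phi\cap\phi\mathcal A\qquad\text{for almost every }y.
\]

Let $\lambda\in\Lambda$. For some $g$, the equality $c(g,y)=\lambda$ holds on a non-null set. There \eqref{eq:coh} gives $\phi_{gy}\ha(\lambda)\phi_y^{-1}\in\mathcal B$, and hence $\phi\ha(\lambda)\phi^{-1}\in\mathcal B$. Similarly, for some $g$ the equality $c(g,Sy)=\lambda$ holds on a non-null set. There $\phi_{gy}^{-1}\hb(\lambda)\phi_y\in\mathcal A$, and hence $\phi^{-1}\hb(\lambda)\phi\in\mathcal A$. We have shown that $\phi\mathcal A\phi^{-1}=\mathcal B$. As $\ha$ and $\hb$ are injective, this defines the automorphism $\theta$.

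If $S$ is the identity, then \eqref{eq:coh} gives $\phi_{gy}=\phi_y$ whenever $c(g,y)=1$. By (E1), $\phi_y$ is almost surely equal to a constant $\phi$. As $c$ takes every value, \eqref{eq:coh} shows that $\phi\ha(\lambda)=\hb(\lambda)\phi$ for all $\lambda$.
\end{proof}

\section{The complexity of the isomorphism problem}\label{sec:complexity}

It remains to pass from $\ha$ back to $\alpha$. We do this first, which proves Theorem \ref{thm:main}. We then apply that theorem to an explicit family of nonergodic transformations.

\subsection{Changing the acting group}

For $i\in\Z$, let $H_i$ be the stabilizer of $i$ in $\FSym(\Z)$, and let $\mathcal W_i$ be the $\sigma$-algebra on $W$ generated by the coordinate $w_i$. The group $\ha(\Gamma)$ preserves $\mathcal W_i$, and the corresponding factor is $\alpha$. The following is a form of the Hewitt--Savage law.

\begin{lemma}\label{lem:HS}
The $\sigma$-algebra of $\ha(H_i)$-invariant sets is $\mathcal W_i$.
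\end{lemma}

\begin{proof}
The sets in $\mathcal W_i$ are invariant. It suffices to show that an invariant function $f\in L^2(W,m)$ with $\mathbb E(f\mid\mathcal W_i)=0$ is zero. We can approximate $f$ in $L^2$ by functions $f'$ that satisfy $\mathbb E(f'\mid\mathcal W_i)=0$, and depend only on $w_i$ and a finite set $I$ of other coordinates. Infinitely many $h\in H_i$ move $I\cap\Z$ off itself, and only finitely many fail to move $I\cap\Lambda$ off itself. So there is $h\in H_i$ with $hI\cap I=\emptyset$. Then $f'$ and $f'\circ\ha(h)$ are conditionally independent given $\mathcal W_i$, and hence orthogonal. Both are at distance $\|f-f'\|_2$ from $f$. As this distance is arbitrarily small, $f=0$.
\end{proof}

To deal with the automorphism $\theta$ in Theorem \ref{thm:transfer}, we go from $\Gamma$ to $G$ by way of $\Z$. In the first step we control the automorphisms of $Y$, and in the second those of $\Lambda$.

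In both steps we use two simple facts about a fixed cocycle. The map $\alpha\mapsto X_\alpha$ is continuous, since $\alpha\mapsto\ha(\lambda)$ is continuous for each $\lambda$. Moreover, if $\alpha\cong\beta$ then $X_\alpha\cong X_\beta$: apply the isomorphism to each coordinate $w_i$, $i\in\Z$.

\begin{proposition}\label{prop:toZ}
For every countable amenable group $\Gamma$, isomorphism on $\Act(\Gamma)$ is Borel reducible to isomorphism on $\Act(\Z)$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{thm:transfer} with $G=\Z$, and with Chacon's transformation as $Y$. Suppose that $\Phi\colon X_\alpha\to X_\beta$ is an isomorphism. By Theorem \ref{thm:chacon}, the associated automorphism $S$ is a power of Chacon's transformation. Composing $\Phi$ with a power of the transformation $X_\beta$, we may assume that $S$ is the identity. Then there is an isomorphism $\phi$ from $\ha$ to $\hb$. By Lemma \ref{lem:HS}, $\phi$ maps $\mathcal W_0$ onto $\mathcal W_0$. It intertwines the actions of $\Gamma$ on this factor, so $\alpha\cong\beta$.
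\end{proof}

\begin{proposition}\label{prop:fromZ}
For every countably infinite amenable group $G$, isomorphism on $\Act(\Z)$ is Borel reducible to isomorphism of free, mixing, zero entropy actions of $G$.
\end{proposition}

\begin{proof}
Taking $\Gamma=\Z$ would only recover a transformation up to inversion. Instead we take the Baumslag--Solitar group $\Gamma=\Z[1/2]\rtimes\langle t\rangle$, where $t$ acts by multiplication by $2$. Let $e\colon\Gamma\to\Z$ be the homomorphism with kernel $\Z[1/2]$ and $e(t)=1$. To a transformation $T\in\Aut(K,\Leb)$ we associate the action $\alpha_T(\gamma)=T^{e(\gamma)}$. Apply Theorem \ref{thm:transfer} with $Y$ as in Theorem \ref{thm:Da}. Then $X_{\alpha_T}$ is free and mixing, and has zero entropy.

Suppose that $X_{\alpha_T}\cong X_{\alpha_{T'}}$, and let $\phi$ and $\theta$ be as in Proposition \ref{prop:fibre}. The set of torsion elements of $\Lambda$ is $\FSym(\Z)$, so $\theta$ preserves this subgroup. Every automorphism of $\FSym(\Z)$ is conjugation by a permutation of $\Z$ \cite[Theorem 8.2A]{DiM}. Thus $\theta(H_0)=H_i$ for some $i\in\Z$. By Lemma \ref{lem:HS}, $\phi$ maps $\mathcal W_0$ onto $\mathcal W_i$.

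The centralizer of $\FSym(\Z)$ in $\Lambda$ is $\Gamma$. Hence $\theta$ preserves $\Gamma$, and also its commutator subgroup $\Z[1/2]$. For $x\in\Z[1/2]$, applying $\theta$ to the relation $txt^{-1}=x^2$ shows that $\theta(t)$ acts on $\Z[1/2]$ by multiplication by $2$. Therefore $e(\theta(t))=1$.

Now $\widehat{\alpha_T}(t)$ acts on the factor $\mathcal W_0$ as $T$, and $\widehat{\alpha_{T'}}(\theta(t))$ acts on the factor $\mathcal W_i$ as $T'$. As $\phi$ conjugates the first map to the second, $T\cong T'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:bireducible}]
The theorem follows by composing the reductions in Propositions \ref{prop:toZ} and \ref{prop:fromZ}. Each class in the corollary, including that of ergodic transformations, consists of actions of an infinite amenable group and contains all its free, mixing, zero entropy actions. By the theorem, isomorphism on any of these classes reduces to isomorphism on any other.
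\end{proof}

\begin{remark}
A measure preserving flow is determined by its restriction to $\mathbb Q$, and an isomorphism between the restrictions of two flows is an isomorphism of the flows. Taking $\Gamma=\mathbb Q$ in Theorem \ref{thm:main}, we see that isomorphism of flows is also Borel reducible to isomorphism of mixing transformations with zero entropy.
\end{remark}

\subsection{Torsion-free abelian groups, and the proof of Theorem \ref{thm:complete}}

As in Hjorth's work \cite{Hj}, we store countable information in the ergodic decomposition of a transformation. Theorem \ref{thm:main} then removes the nonergodicity.

\begin{lemma}\label{lem:tfab}
Isomorphism of countably infinite torsion-free abelian groups is Borel reducible to isomorphism on $\Act(\Z)$.
\end{lemma}

\begin{proof}
Let $A$ be a torsion-free abelian group with underlying set $\N$, and let $\T=\mathbb R/\Z$. Its dual group $A^*$ is a closed subgroup of $\T^{\N}$, with nonatomic Haar measure $m_A$. Consider the transformation
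\[
T_A(x,x')=(x,\ x'+x)
\]
of $(A^*\times A^*,m_A\times m_A)$.

The Fourier coefficient of $m_A$ at a finitely supported vector $(n_a)_{a\in\N}$ is $1$ if $\sum n_aa=0$ in $A$, and $0$ otherwise. So $m_A$ depends on $A$ in a Borel way. Fix a Borel isomorphism from $\T^{\N}\times\T^{\N}$ to $K$, and compose it with the distribution function of the image of $m_A\times m_A$. This identifies $T_A$ with an element of $\Aut(K,\Leb)$ that is a Borel function of $A$.

If $A\cong B$, then clearly $T_A\cong T_B$. For the converse, let $a\in A$ be nonzero. As $a$ has infinite order, $x(a)$ is uniformly distributed on $\T$ when $x$ has law $m_A$. Thus almost every $x\in A^*$ is injective as a homomorphism $A\to\T$. For such $x$, the rotation of $A^*$ by $x$ is ergodic, and its group of eigenvalues is $x(A)\cong A$. These rotations are the ergodic components of $T_A$. An isomorphism from $T_A$ to $T_B$ sends almost every ergodic component isomorphically onto an ergodic component, so it implies that $A\cong B$.
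\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete} and Corollary \ref{cor:all}]
Let $G$ be a countably infinite amenable group. By Lemma \ref{lem:tfab} and Theorem \ref{thm:main}, isomorphism of countably infinite torsion-free abelian groups is Borel reducible to isomorphism of free, mixing, zero entropy actions of $G$. Theorem \ref{thm:complete} now follows from Theorem \ref{thm:tfab}. As mixing actions are ergodic, this proves Corollary \ref{cor:all} for amenable groups. The remaining case is Theorem \ref{thm:GL}.
\end{proof}

We used the amenability of $G$ to obtain the action of $\Z$ and to apply entropy theory, and the amenability of $\Gamma$ to obtain \eqref{eq:folner}. We do not know whether either hypothesis is necessary in Theorem \ref{thm:main}.

\begin{question}
Is isomorphism of ergodic transformations Borel reducible to isomorphism of free ergodic actions of $G$, for every countable nonamenable group $G$? Is isomorphism of actions of a nonabelian free group Borel reducible to isomorphism of ergodic transformations?
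\end{question}

\begin{thebibliography}{99}

\bibitem{CV} N. Carrasco-Vargas. Translation-like actions by $\Z$, the subgroup membership problem, and Medvedev degrees of effective subshifts. arXiv:2303.14820, 2023.

\bibitem{Da} A. I. Danilenko. Mixing actions of zero entropy for countable amenable groups. \emph{Colloq. Math.} 145, 2016.

\bibitem{dJ78} A. del Junco. A simple measure-preserving transformation with trivial centralizer. \emph{Pacific J. Math.} 79, 1978.

\bibitem{dJ81} A. del Junco. Disjointness of measure-preserving transformations, minimal self-joinings and category. In \emph{Ergodic Theory and Dynamical Systems I}, Progr. Math. 10. Birkh\"auser, 1981.

\bibitem{DiM} J. D. Dixon and B. Mortimer. \emph{Permutation Groups}. Springer, 1996.

\bibitem{DM} R. Downey and A. Montalb\'an. The isomorphism problem for torsion-free abelian groups is analytic complete. \emph{J. Algebra} 320, 2008.

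\bibitem{Dy} H. A. Dye. On groups of measure preserving transformations I. \emph{Amer. J. Math.} 81, 1959.

\bibitem{ET} I. Epstein and A. T\"ornquist. The Borel complexity of von Neumann equivalence. arXiv preprint, 2011.

\bibitem{Fo} M. Foreman. The complexity of the structure and classification of dynamical systems. arXiv preprint, 2022.

\bibitem{FRW} M. Foreman, D. J. Rudolph and B. Weiss. The conjugacy problem in ergodic theory. \emph{Ann. of Math.} 173, 2011.

\bibitem{FW} M. Foreman and B. Weiss. An anti-classification theorem for ergodic measure preserving transformations. \emph{J. Eur. Math. Soc.} 6, 2004.

\bibitem{GL} E. Gardella and M. Lupini. On the classification problem of free ergodic actions of nonamenable groups. \emph{Adv. Math.}, 2021.

\bibitem{GTW} E. Glasner, J.-P. Thouvenot and B. Weiss. Entropy theory without a past. \emph{Ergodic Theory Dynam. Systems} 20, 2000.

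\bibitem{GS} V. Ya. Golodets and S. D. Sinel'shchikov. Locally compact groups appearing as ranges of cocycles of ergodic $\Z$-actions. \emph{Ergodic Theory Dynam. Systems} 5, 1985.

\bibitem{Hj} G. Hjorth. On invariants for measure preserving transformations. \emph{Fund. Math.} 169, 2001.

\bibitem{Je} E. Jeandel. Translation-like actions and aperiodic subshifts on groups. arXiv:1508.06419, 2015.

\bibitem{KeC} A. S. Kechris. \emph{Classical Descriptive Set Theory}. Springer, 1995.

\bibitem{KeG} A. S. Kechris. \emph{Global Aspects of Ergodic Group Actions}. American Mathematical Society, 2010.

\bibitem{Ku} P. Kunde. Anti-classification results for weakly mixing diffeomorphisms. \emph{Math. Ann.}, 2024.

\bibitem{McD} C. McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}. Cambridge University Press, 1989.

\bibitem{OW} D. S. Ornstein and B. Weiss. Ergodic theory of amenable group actions I: the Rohlin lemma. \emph{Bull. Amer. Math. Soc.} 2, 1980.

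\bibitem{PS} G. Paolini and S. Shelah. Torsion-free abelian groups are Borel complete. \emph{Ann. of Math.} 199, 2024.

\bibitem{RW} D. J. Rudolph and B. Weiss. Entropy and mixing for amenable group actions. \emph{Ann. of Math.} 151, 2000.

\bibitem{Se} B. Seward. Burnside's problem, spanning trees and tilings. \emph{Geom. Topol.} 18, 2014.

\bibitem{Ti} S. V. Tikhonov. A complete metric in the set of mixing transformations. \emph{Sb. Math.} 198, 2007.

\bibitem{vN} J. von Neumann. Zur Operatorenmethode in der klassischen Mechanik. \emph{Ann. of Math.} 33, 1932.

\bibitem{WZ} T. Ward and Q. Zhang. The Abramov--Rokhlin entropy addition formula for amenable group actions. \emph{Monatsh. Math.} 114, 1992.

\end{thebibliography}
\end{document}
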